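\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.0in]{geometry}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rema}[theo]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\p}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\Dir}{\mathrm D}
\newcommand{\Neu}{\mathrm N}
\newcommand{\nn}{\mathbf n}
\newcommand{\lcal}{\mathcal L}
\newcommand{\rcal}{\mathcal R}
\newcommand{\bcal}{\mathcal B}
\newcommand{\pcal}{\mathcal P}
\newcommand{\qcal}{\mathcal Q}
\newcommand{\zcal}{\mathcal Z}
\newcommand{\hcal}{\mathcal H}
\DeclareMathOperator{\Lsp}{Lsp}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\diam}{diam}

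\title[Prescribing wave trace invariants of analytic domains]{Wave trace invariants of analytic convex plane domains can be prescribed, and can all vanish}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the only restriction on the Dirichlet (resp. Neumann) wave trace invariants of a real analytic, strictly convex plane domain at a non-degenerate length is that they grow at most factorially. In particular they can all vanish, so the Poisson relation can be a strict inclusion for analytic domains. In the Dirichlet case this can happen at twice the diameter. The main step is to solve a nonlinear Cousin problem for the Borel transforms of the invariants of two orbits, whose length functions have Hessians of different index.
\end{abstract}

\maketitle
\refstepcounter{section}

The length of a periodic billiard orbit of a plane domain is called `silent' if the wave trace of the domain is smooth near it. A silent length requires several orbits of equal length, and infinitely many identities between the Taylor coefficients of the boundary at their vertices. For a real analytic boundary, the Taylor series at one vertex already determines those at all the others. We show that these identities can nevertheless be satisfied by analytic convex domains. More generally, we determine all the singularities which the wave trace of such a domain can have at a non-degenerate length.

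We first fix the terminology. A \emph{strictly convex domain} is a bounded domain $\Omega\subset\R^2$ whose boundary is a smooth closed curve of positive curvature. Let $\lambda_j^2$ be the eigenvalues of $-\Delta$ on $\Omega$ with the boundary condition $B=\Dir$ (Dirichlet) or $B=\Neu$ (Neumann), and let $w^B_\Omega(t)=\sum_j\cos t\lambda_j$. Let $\Lsp(\Omega)$ be the set of lengths of periodic billiard orbits, iterates included. The Poisson relation of Andersson and Melrose \cite{AM77} is the inclusion
\begin{equation}\label{POISSON}
\operatorname{sing\,supp} w^B_\Omega\ \subset\ \{0\}\cup\pm\overline{\Lsp(\Omega)}.
\end{equation}
We say that $L\in\Lsp(\Omega)$ is a \emph{non-degenerate length} if:
\begin{enumerate}
\item $L$ is not a multiple of the perimeter $|\p\Omega|$;
\item every periodic orbit $\gamma$ of length $L$ is non-degenerate, i.e. $1$ is not an eigenvalue of its linear Poincar\'e map.
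\end{enumerate}
Such a length is isolated. If $\hat\rho\in C_0^\infty(\R)$ is real, equals $1$ near $L$ and has small support, then by the trace formula of Guillemin and Melrose \cite{GM79},
\begin{equation}\label{INV}
\int\hat\rho(t)\,e^{ikt}\,w^B_\Omega(t)\,dt\ \sim\ e^{ikL}\sum_{j=0}^\infty\beta_j\,(ik)^{-j},\qquad k\to+\infty .
\end{equation}
The complex numbers $\beta_j$ are the \emph{wave trace invariants at $L$}. Since $w_\Omega^B$ is real, $L$ is silent if and only if they all vanish.

\begin{theo}\label{MAIN}
Fix $B\in\{\Dir,\Neu\}$ and $L>0$. For a sequence $\{\beta_j\}_{j\ge0}$ of complex numbers, the following are equivalent.
\begin{enumerate}
\item There is a real analytic strictly convex domain for which $L$ is a non-degenerate length with wave trace invariants $\beta_j$.
\item There is a constant $C$ such that $|\beta_j|\le C^{j+1}j!$ for all $j$.
\end{enumerate}
In particular, \eqref{POISSON} is a strict inclusion for some real analytic strictly convex domains.
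\end{theo}

The content of the theorem is that (2) implies (1); the converse is a routine estimate for analytic symbols. The construction also gives information on which lengths can be silent, and in which domains.

\begin{theo}\label{DIAM}
There is a real analytic strictly convex domain $\Omega$ such that $w^{\Dir}_\Omega$ is smooth near $t=2\diam\Omega$, while $w^{\Neu}_\Omega$ is singular there.
\end{theo}

\begin{theo}\label{DENSE}
For either boundary condition, every strictly convex domain is a $C^\infty$ limit of real analytic strictly convex domains which have a silent length.
\end{theo}

The question whether cancellations can make the Poisson relation strict is discussed in Zelditch's survey \cite[Section 4]{Ze04}. Equality holds for generic smooth strictly convex domains, by the work of Petkov and Stoyanov \cite{PS17}. Marvizi and Melrose \cite{MM82} showed that, under a non-coincidence condition, the extreme lengths of orbits with winding number one and many reflections are singularities. In the opposite direction, the closest result is that of Koval and Vig \cite{KV24}, which builds on \cite{KKV24} and from which we take the word `silent'. For each finite $N$ they construct smooth perturbations of any ellipse whose Dirichlet wave trace is $C^N$ near some length, and they leave the case $N=\infty$ open. Theorem \ref{DENSE} gives $N=\infty$ with an analytic boundary. To our knowledge, no analytic plane domain with a silent length was known.

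The analytic class is the setting of the inverse spectral theorems of Zelditch \cite{Ze09} and of Hezari and Zelditch \cite{HZ21}. They recover a symmetric domain from the invariants of a bouncing ball orbit, under the hypothesis that the relevant lengths have multiplicity one. Theorem \ref{DIAM} shows that, without a hypothesis of this kind, a bouncing ball orbit of an analytic convex domain need not produce any singularity at its length.

The present article starts from an idea of \cite{HZ21}. There the Maslov index is computed from the signature of the Hessian of the length function. This separates orbits whose leading amplitudes have the same modulus, after which the invariants determine the Taylor coefficients of the boundary one after another. We use the signature for the opposite purpose, and we use it twice. First, it gives two orbits opposite Maslov factors, so that their invariants are subtracted. As in \cite{KV24}, we do this with nearly degenerate orbits having different numbers of reflections. Solving for Taylor coefficients then gives any finite number of the required identities.

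The second use is new, and it replaces Borel's lemma, which is not available for analytic curves. We form the convergent series $\sum b_jy^{2j}/(2j-1)!!$ from the invariants $b_j$ of one orbit. (The use of Borel transforms for semiclassical expansions goes back to Balian and Bloch \cite{BB74}.) Suppose the boundary is changed near one vertex by means of a function $z(y)$. To leading order the series changes by $z'(y)$ if the Hessian is negative definite, and by $z'(iy)$ if it has one positive direction. To obtain an analytic closed curve we need $z$ to continue analytically along the real axis, which a given convergent series need not do. But every convergent series is the sum of one which continues along the real axis and one which continues along the imaginary axis. Two orbits of different index can therefore share the correction between them.

\begin{rema}
The boundaries we construct extend holomorphically only to thin strips. We do not know whether Theorem \ref{DENSE} holds in the $C^\omega$ topology used in \cite{HZ21}. We also make no claim about the multiples $2L,3L,\dots$ of the silent length.
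\end{rema}

\section{Wave trace invariants associated to a marked orbit}\label{WAVE}

Throughout, $\Omega$ is strictly convex and contains the origin, its boundary is oriented counterclockwise, $\nu$ is the inward unit normal and $\nn=-\nu$. We write $\phi$ for the angle between a link and the normal at a vertex. If $X$ parametrizes $\p\Omega$, the periodic orbits with $q$ reflections are the critical points of
$$\lcal(s_1,\dots,s_q)=\sum_{j\in\Z/q\Z}|X(s_{j+1})-X(s_j)|,\qquad s_{j+1}\ne s_j .$$
An orbit is non-degenerate if and only if it is a non-degenerate critical point \cite{KT91}. We identify orbits which differ by the starting point or the orientation.

The following lemma is a version of the bound on the number of reflections in \cite[Section 4]{HZ21}.

\begin{lemm}\label{STABLE}
Let $L$ be a non-degenerate length of $\Omega$. Then there are finitely many orbits of length $L$. In any domain sufficiently $C^3$-close to $\Omega$, their continuations are the only periodic orbits with length sufficiently close to $L$.
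\end{lemm}

\begin{proof}
Let $\Omega_n\to\Omega$ in $C^3$ and let $\gamma_n$ be periodic orbits of $\Omega_n$ whose lengths tend to $L$. A chord making a small angle $\alpha$ with the boundary has length comparable to $\alpha$, subtends an arc $1+O(\alpha)$ times as long, and makes the angle $\alpha+O(\alpha^2)$ at its other end. So while $\alpha$ is small, $\log\alpha$ changes by at most a constant times the distance travelled. If the least angle of $\gamma_n$ tended to zero along a subsequence, so would the greatest, and $L$ would be a multiple of $|\p\Omega|$. Hence the angles are bounded below, the numbers of reflections are bounded, and a subsequence of $\gamma_n$ converges to an orbit of $\Omega$ of length $L$. Both assertions now follow from non-degeneracy.
\end{proof}

\subsection{A boundary integral for the wave trace}

Boundary integral formulae for the invariants are given in \cite{Ze09,KKV24}. We need one whose amplitudes can be estimated to all orders, and we need the dependence of the Maslov factor on $q$. We therefore derive one here.

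A \emph{formal wave} is a formal solution $u=e^{ik\psi}\sum u_m(ik)^{-m}$ of $(\Delta+k^2)u=0$, possibly multiplied by a power of $k$. Suppose it is incident at a boundary point, i.e. $\p_\nu\psi<0$. There is a unique reflected formal wave $u^{\mathrm r}$, with $\psi^{\mathrm r}=\psi$ and $\p_\nu\psi^{\mathrm r}>0$ on the boundary, such that $u+u^{\mathrm r}$ satisfies the boundary condition. Its remaining Cauchy datum is denoted by
$$\rcal u=\p_\nu(u+u^{\mathrm r})|_{\p\Omega}\quad(B=\Dir),\qquad \rcal u=(u+u^{\mathrm r})|_{\p\Omega}\quad(B=\Neu).$$
To leading order, $\rcal u=-2ik\cos\phi\;u$, resp. $\rcal u=2u$. With $R=|x-x'|$, the outgoing Green's function $\frac i4H_0^{(1)}(kR)$ has as its expansion the formal wave
\begin{equation}\label{GREEN}
G(x,x')=\frac{-1}{2ik}\Big(\frac k{2\pi i}\Big)^{1/2}\frac{e^{ikR}}{\sqrt R}\sum_{m\ge0}\frac{((2m-1)!!)^2}{8^m\,m!}(ikR)^{-m},
\end{equation}
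where $i^{1/2}=e^{i\pi/4}$ and $(-1)!!=1$. Put $\epsilon_\Dir=-1$ and $\epsilon_\Neu=1$.

\begin{prop}\label{TRACE}
If $L$ is a non-degenerate length, the left side of \eqref{INV} is asymptotic to the sum, over the orbits $\gamma$ of length $L$, of the stationary phase expansions at $\gamma$ of
\begin{equation}\label{IGAMMA}
I_\gamma(k)=\epsilon_B^q\Big(\frac k{2\pi i}\Big)^{q/2}\int e^{ik\lcal(s)}\sum_{m\ge0}a_m(s)(ik)^{-m}\,ds_1\cdots ds_q .
\end{equation}
The amplitudes $a_m$, defined in the proof, are real, and $a_0>0$ at $\gamma$.
\end{prop}

\begin{proof}
Let $s$ be arclength. Let $\varphi_j$ be real orthonormal eigenfunctions, let $\varphi_j^b=\p_\nu\varphi_j|_{\p\Omega}$, resp. $\varphi_j|_{\p\Omega}$, and put
$$K(t,s,s')=\sum_j\frac{\sin t\lambda_j}{\lambda_j}\,\varphi_j^b(s)\varphi_j^b(s').$$
Rellich's identity says that $2\lambda_j^2$ is the integral of $(\varphi_j^b)^2$, resp. $\lambda_j^2(\varphi_j^b)^2-(\p_s\varphi^b_j)^2$, against $X\cdot\nn\,ds$. Hence
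\begin{equation}\label{RELLICH}
-2\,\p_tw^B_\Omega(t)=\int_{\p\Omega}(\qcal K)(t,s,s)\,X\cdot\nn\,ds,
\end{equation}
with $\qcal=1$, resp. $\qcal=-\p_t^2-\p_s\p_{s'}$. This is the case of dilations in the variational formula of \cite{HZ12}.

Solve the wave equation with zero initial data and boundary source $g$, meaning $u=g$, resp. $-\p_\nu u=g$. By Green's formula, $K$ is for $t>0$ the kernel of the map sending $g$ to $\p_\nu u$, resp. $u$, on the boundary. We use two standard facts (\cite{AM77,GM79,PS17}; see \cite[Section 2]{HZ12} for the boundary traces). The wave front set of $K$ in $t>0$ lies over the pairs of boundary covectors joined by a billiard trajectory or a gliding ray of length $t$. Microlocally along a transversally reflected trajectory, the solution is given modulo $C^\infty$ by geometric optics. By the first fact, only closed trajectories of length $L$ contribute to the singularity of \eqref{RELLICH} at $L$. None of them glides, since $L\notin\N|\p\Omega|$.

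We apply the second fact after a Fourier transform in $t$. By Green's formula again, $u(t,x)$ is the integral of $g$ against the Cauchy datum of the wave kernel with pole at $x$. The part which reaches $x$ without reflection therefore has the kernel
$$\pcal(x,s)=\rcal[G(x,\cdot)](s),$$
which is a formal wave in $x$. When $\pcal g$ arrives at the boundary it contributes $\rcal\pcal g$ to the output. Its reflection is the wave with source $Tg$, where $T=-\pcal|_{\p\Omega}$, resp. $T=\p_\nu\pcal|_{\p\Omega}$. Thus a $q$-periodic point of the billiard map contributes to the Fourier transform of \eqref{RELLICH} the stationary phase expansion of
\begin{equation}\label{CHAIN}
\int\big(\qcal\,[(\rcal\pcal)\circ T^{q-1}]\big)(s,s)\;X\cdot\nn\,ds,
\end{equation}
where $-\p_t^2$ is replaced by $k^2$ in $\qcal$. This is a $q$-fold integral with phase $\lcal$. The left side of \eqref{RELLICH} gives $2ik$ times the left side of \eqref{INV}, modulo $O(k^{-\infty})$. We define $2ikI_\gamma$ to be the sum of \eqref{CHAIN} over the periodic points belonging to $\gamma$, with the variables relabelled.

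By \eqref{GREEN}, the kernel of $T$ is $\epsilon_B(k/2\pi i)^{1/2}e^{ikR}$ times a series in $(ik)^{-1}$ with real coefficients and positive leading term. The other factors in \eqref{CHAIN} are real in the same sense. For both boundary conditions, the leading term of $\qcal[(\rcal\pcal)\circ T^{q-1}]$ at the orbit is that of $2ik\cos\phi\;T^q$; in the Neumann case $\qcal$ contributes $k^2\cos^2\phi$. Since $X\cdot\nn>0$, the proposition follows.
\end{proof}

Note that \eqref{CHAIN} defines the amplitudes $a_m$ near any periodic orbit, degenerate or not.

\subsection{Reduction to one vertex}

\begin{defi}
A \emph{marked orbit} is a periodic orbit with distinct vertices, one of which, $v$, is singled out, such that the Hessian of $\lcal$ in the variables of the other vertices is negative definite. For $x\in\R^2$ near $v$, let $S(x)$ be the critical value of the length of the polygon with one vertex at $x$ and the others on $\p\Omega$, near the unmarked vertices. The orbit is \emph{flat} if $S$ is constant on $\p\Omega$ near $v$.
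\end{defi}

The function $S$ depends only on the arcs of the boundary at the unmarked vertices, and $\nabla S(v)=2\cos\phi\;\nn\neq0$. Let $Y(y)$ be any regular, positively oriented parametrization of the boundary with $Y(0)=v$. Stationary phase in the $q-1$ unmarked variables turns \eqref{IGAMMA} into
\begin{equation}\label{ONEDIM}
I_\gamma(k)\sim\iota^q\,e^{i\pi/4}\sqrt{\frac k{2\pi}}\int e^{ikS(Y(y))}\sum_{m\ge0}A_m[Y](y)\,(ik)^{-m}\,dy,\qquad
\iota=\begin{cases}i,&B=\Dir,\\-i,&B=\Neu.\end{cases}
\end{equation}
Put $c_l=Y^{(l+1)}/l!$ for $l\ge1$, and give both components of $c_l$ the weight $l$. A monomial $c^\alpha$ in these components has a degree $|\alpha|$ and a weight $\wt(\alpha)$. The next proposition is proved in the Appendix.

\begin{prop}\label{SYMBOL}
\begin{enumerate}
\item We have
$$A_m[Y]=\sum_{\wt(\alpha)\le m}A_{m,\alpha}(Y,Y')\,c^\alpha ,$$
where the $A_{m,\alpha}(x,\xi)$ are smooth real functions which depend only on the arcs at the unmarked vertices. The function $A_0(x,\xi)$ is homogeneous of degree one in $\xi$, and $A_0(v,Y'(0))>0$.
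\item Suppose the unmarked arcs are analytic, and replace them by normal graphs $X+f\nn$, where $f$ is bounded and holomorphic on fixed small complex discs about the unmarked vertices. Then $S$ and the $A_{m,\alpha}$ are holomorphic in $(f,x,\xi)$ on a neighborhood of $(0,v,Y'(0))$ independent of $m$, and there $|A_{m,\alpha}|\le C^{m+1}m!$.
\item At any non-degenerate length of an analytic strictly convex domain, $|\beta_j|\le C^{j+1}j!$.
\end{enumerate}
\end{prop}

Write $[y^n]$ for the $n$th Taylor coefficient at $y=0$. Evaluating the Gaussian moments in \eqref{ONEDIM}, we obtain:

\begin{coro}\label{BJ}
Suppose $S(Y(y))=L+\sigma y^2/2$ with $\sigma\ne0$. Then $\gamma$ is non-degenerate. The number $n_+$ of positive eigenvalues of its Hessian is $1$ if $\sigma>0$ and $0$ if $\sigma<0$, and
$$I_\gamma(k)\sim\iota^q\,i^{n_+}e^{ikL}\sum_{j\ge0}b_j(\gamma)(ik)^{-j},$$
where
\begin{equation}\label{BFORM}
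b_j(\gamma)=|\sigma|^{-1/2}\sum_{m+n=j}(2n-1)!!\,(-\sigma)^{-n}\,[y^{2n}]A_m[Y].
\end{equation}
The $b_j(\gamma)$ are real, and $b_0(\gamma)>0$.
\end{coro}

The factor $i^{n_+}$ is the one found in \cite[Section 2]{HZ21}.

\section{Analytic domains with prescribed invariants}\label{REALSECT}

\begin{defi}
A \emph{pair} $\pi=(\gamma_-,\gamma_+)$ consists of two marked orbits whose numbers of reflections satisfy $\iota^{q_+-q_-}=i$. Its \emph{phase} is $e_\pi=\iota^{q_-}$. A \emph{configuration} of length $L\notin\N|\p\Omega|$ is a finite non-empty set of pairs, all of whose orbits have length $L$, and in which no two orbits share a vertex. It is \emph{flat} if all its orbits are flat.
\end{defi}

Two marked orbits whose numbers of reflections differ by $1$ modulo $4$ form a pair, in an order which depends on $B$. If $n_+(\gamma_-)=0$ and $n_+(\gamma_+)=1$, and both orbits are non-degenerate, then by Corollary \ref{BJ} the pair contributes $e_\pi\big(b_j(\gamma_-)-b_j(\gamma_+)\big)$ to $\beta_j$. All three theorems rest on the following result.

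\begin{prop}\label{REAL}
Let $\Omega$ be a strictly convex domain with a flat configuration of length $L$. For each of its pairs $\pi$, let $\beta_j^\pi$ be real numbers with $|\beta^\pi_j|\le C^{j+1}j!$. Then every $C^\infty$ neighborhood of $\Omega$ contains a real analytic domain for which $L$ is a non-degenerate length, with invariants $\beta_j=\sum_\pi e_\pi\beta_j^\pi$.
\end{prop}

We may assume that the neighborhood is open in the $C^{2J}$ topology, for some $J\ge2$.

\subsection{The first $J$ invariants}

\begin{lemm}\label{FINITE}
The neighborhood contains an analytic domain $\Omega_0$ with a configuration of length $L$, close to the given one, such that:
\begin{enumerate}
\item its orbits are non-degenerate, and there is no other orbit of length $L$;
\item for each pair, $n_+(\gamma_-)=0$, $n_+(\gamma_+)=1$, and $b_j(\gamma_-)-b_j(\gamma_+)=\beta^\pi_j$ for $j<J$.
\end{enumerate}
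\end{lemm}

\begin{proof}
We make four perturbations, each arbitrarily small in $C^\infty$. Let $V$ be the set of vertices of the configuration.

\emph{Step 1: other orbits with vertices in $V$.} Call $(a,b,c)\in V^3$ stray if $a\ne b\ne c$, the segment $ab$ is not a link of the configuration, and $ab$, $bc$ obey the law of reflection at $b$. Given a stray triple, move $a$ slightly along the ellipse through $a$ whose foci are its two neighbors on its orbit (a circle if $q=2$). This preserves the length of the polygon. Adjust the boundary near $a$ and its neighbors so that the polygon is again an orbit. Then restore flatness by splicing in the new level curve $\{S=L\}$ near the marked vertex. This is a small change, because the old arc was the old level curve.

The ellipse is tangent to $\p\Omega$ at $a$, hence transversal to $ab$, so the direction of $ab$ has changed. The point $b$ and its normal have not, and neither has $c$ if $c\ne a$. So the triple is no longer stray, whether or not $c=a$. A small move creates no new stray triple. After finitely many moves, the only periodic orbits with all vertices in $V$ are those of the configuration and their iterates. The remaining steps preserve $V$ and the normals at $V$.

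\emph{Step 2: unfolding the flat orbits.} For each orbit, parametrize the flat arc by $u$, with $u=0$ at $v$, in such a way that $A_0\equiv1$ along it. This is possible by Proposition \ref{SYMBOL}(1). Let $\Xi(u,h)$ be the point on the normal line at $u$ where $S=L+h$. For a given pair, consider the arcs
$$Y_+(y)=\Xi_+\big(y,\ \ep^2y^2/2\big),\qquad Y_-(y)=\Xi_-\Big(y+\sum_{j<J}\tau_jy^{2j+1},\ -\ep^2y^2/2\Big).$$
Corollary \ref{BJ} applies with $\sigma=\pm\ep^2$, $\ep>0$, and gives
$$\ep^{2j+1}b_j(\gamma_\pm)=\sum_{m+n=j}(2n-1)!!\,(\mp1)^n\ep^{2m}\,[y^{2n}]A_m[Y_\pm].$$
Thus $\ep^{2j+1}\big(b_j(\gamma_-)-b_j(\gamma_+)-\beta_j^\pi\big)$ extends smoothly to $(\ep,\tau)$ near $(0,0)$. At $\ep=0$ we have $A_0[Y_+]=1$ and $A_0[Y_-]=1+\sum(2j+1)\tau_jy^{2j}$, so it equals $(2j+1)!!\,\tau_j$. By the implicit function theorem it vanishes for all $j<J$ at some $\tau=\tau(\ep)\to0$. In the coordinates $(u,h)$ the new arcs are graphs over a fixed interval, of size $O(\ep^2)$ in $C^\infty$. Multiply these graphs by a cutoff with values in $[0,1]$, equal to $1$ near $u=0$, and fix a small $\ep>0$. The orbits are now non-degenerate and (2) holds.

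\emph{Step 3: the remaining orbits.} Let $\chi\ge0$ be a smooth function on the boundary which vanishes to infinite order on $V$ and is positive elsewhere. Consider the curves $X-t\chi\nn$ for small $t>0$. For fixed $q$, regard $\lcal$ as a function of $(t,s)$, on the open set where not all the vertices lie in $V$. Where $\nabla_s\lcal=0$ we have $\p_t\lcal<0$, because each vertex is fixed or moves inward and at least one moves. So $\{\lcal=L\}$ is a smooth hypersurface, and the critical points of $t$ on it are exactly the orbits of length $L$ with a vertex outside $V$. By Sard's theorem, for almost every $t$ there are no such orbits for any $q$. Now (1) holds as well.

\emph{Step 4: approximation.} Approximate the radial function of the boundary by a trigonometric polynomial with the same jets at $V$, up to an order high enough to determine the $b_j$ with $j<J$. This preserves (2), and it preserves (1) by Lemma \ref{STABLE}.
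\end{proof}

From now on $\Omega_0$ is fixed. Constants may depend on it, but not on the small parameter $r$ introduced next.

\subsection{A splitting lemma}

Let $W_r$ be the Banach algebra of power series $F=\sum F_ny^n$ with $\|F\|_r=\sum|F_n|r^n<\infty$. Let $\zcal_r$ be the space of odd series $Z$ with norm $\|Z\|=\|Z'\|_r<\infty$. Note that $\|Z\|_r\le r\|Z\|$.

\begin{lemm}\label{SPLIT}
There are linear maps $Z\mapsto z_\pm$ of $\zcal_r$ to itself, bounded uniformly in $r$ and preserving series with real coefficients, such that
\begin{equation}\label{COUSIN}
z_-'(y)-z_+'(iy)=Z'(y).
\end{equation}
The functions $z_\pm$ extend holomorphically to the complement in $\C$ of a compact subset of $\{|y|=r\}\setminus\R$, and
\begin{equation}\label{ZEST}
|z_\pm(y)|\le\frac{Cr^2\|Z\|}{|y|}\quad(|y|\ge2r),\qquad\sup_\R|z_\pm^{(n)}|\le C_nr^{1-n}\|Z\|.
\end{equation}
\end{lemm}

\begin{proof}
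Writing $Z(y)=r\tilde Z(y/r)$ reduces the lemma to $r=1$. Take a smooth real function $\chi$ on the unit circle, invariant under $y\mapsto-y$ and $y\mapsto\bar y$, equal to $0$ near $\pm1$ and to $1$ near $\pm i$. Let $Z_1$, $Z_2$ be the Cauchy integrals of $\chi Z$, $(1-\chi)Z$ over the circle. They are odd, and $Z_1+Z_2=Z$ in the disc. Multiplication by $\chi$ is bounded for the norm $\sum(1+|n|)|\hat F(n)|$, and in the disc the Cauchy integral deletes the negative Fourier modes. So $Z_1,Z_2\in\zcal_1$ with norm $O(\|Z\|)$. Each is holomorphic off the support of its density. Put $z_-=Z_1$ and $z_+(y)=-iZ_2(-iy)$. Then \eqref{COUSIN} holds, and \eqref{ZEST} follows from the Cauchy integrals.
\end{proof}

\subsection{The Borel transform of the invariants}

Let $X:\R/2\pi\Z\to\R^2$ be an analytic parametrization of $\p\Omega_0$, and let $\theta_a$ be the parameter of the vertex $a\in V$. In the cylinder $\C/2\pi\Z$ we choose small discs $D_a$ centered at the $\theta_a$, with disjoint closures. The discs at the unmarked vertices are chosen first. Those at the marked vertices have a radius $\delta$, chosen small afterwards. A small element $f=(f_a)$ of
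$$\hcal=\bigoplus_{a\in V}H^\infty(D_a)$$
describes arcs $X+f_a\nn$, which for the moment are unrelated to each other.

Let $\gamma=\gamma_\pm$ be an orbit of the configuration, with marked vertex $v$, and put $\sigma=\pm1$ accordingly. Let $S_f$ be the function $S$ of Proposition \ref{SYMBOL}(2). On $D_v$ the function $S_f(X+f_v\nn)$ has a non-degenerate critical point $\theta_f$ near $\theta_v$, with critical value $L_\gamma(f)$. If $\delta$ and $f$ are small, then $2\sigma\big(S_f(X+f_v\nn)-L_\gamma(f)\big)/(\theta-\theta_f)^2$ is uniformly close to a positive constant on $D_v$. Taking its square root, we get
$$S_f(X+f_v\nn)=L_\gamma(f)+\sigma u_f^2/2 .$$
Here $u_f\in H^\infty(D_v)$ depends holomorphically on $f$, and $|u_f|\ge c>0$ on the annulus
$$U_v=\{\delta/2<|\theta-\theta_v|<\delta\}.$$

Let $\eta_f(\theta,h)$ be the solution $\eta$ of $S_f(X(\theta)+\eta\,\nn(\theta))=L_\gamma(f)+h$. It is holomorphic on a neighborhood of $(\theta_v,0)$ which does not depend on $\delta$. We fix $\delta$ so small that, for small $f$, the points $(\theta,\sigma u_f(\theta)^2/2)$, $\theta\in D_v$, lie in a compact subset of this neighborhood. Then $f_v=\eta_f(\theta,\sigma u_f^2/2)$. For $(u,h)$ near $(0,0)$ put
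$$\Xi_f(u,h)=X(\theta)+\eta_f(\theta,h)\,\nn(\theta),\quad\text{where }\theta=u_f^{-1}(u),$$
and let $\xi_f=\p_u\Xi_f(0,0)$ and $a_\gamma(f)=A_0(\Xi_f(0,0),\xi_f)$. Thus $a_\gamma(0)=b_0(\gamma)>0$.

To each pair $\pi$ we attach an unknown $Z=Z_\pi\in\zcal_r$. For $\gamma=\gamma_\pm$ in this pair we set $z_\gamma=z_\pm/a_\gamma(0)$, and we replace the arc at the marked vertex by
\begin{equation}\label{NEWARC}
Y(y)=\Xi_f\big(y+z_\gamma(y),\ \sigma y^2/2\big).
\end{equation}
The point of this form is that $S_f(Y(y))=L_\gamma(f)+\sigma y^2/2$ exactly, whatever $Z$ is. Define $b_j$ by \eqref{BFORM}, for complex data as well, and let
$$\bcal_\gamma(f,Z)=\sum_{j\ge0}\frac{b_j}{(2j-1)!!}\,y^{2j}.$$

\begin{lemm}\label{BOREL}
For small $r$, $\bcal_\gamma$ is a holomorphic map into $W_r$ from a ball about the origin of $\hcal\oplus\zcal_r$ whose radius is independent of $r$. Uniformly on this ball,
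$$\bcal_{\gamma_-}=a_{\gamma_-}(f)\big(1+z_{\gamma_-}'(y)\big)+O(r),\qquad
\bcal_{\gamma_+}=a_{\gamma_+}(f)\big(1+z_{\gamma_+}'(iy)\big)+O(r).$$
\end{lemm}

\begin{proof}
In $W_r$ both arguments of $\Xi_f$ in \eqref{NEWARC} are $O(r)$. Hence
$$Y=\Xi_f(0,0)+O(r),\qquad Y'=(1+z_\gamma')\,\xi_f+O(r).$$
If the ball and $r$ are small, $Y-v$ and $Y'-\xi_0$ are small in $W_r$. We may then substitute them into the power series of $A_{m,\alpha}$ at $(v,\xi_0)$, and Proposition \ref{SYMBOL}(2) gives $\|A_{m,\alpha}(Y,Y')\|_r\le C^{m+1}m!$.

By homogeneity, $A_0[Y]=a_\gamma(f)(1+z_\gamma')+O(r)$. The terms of \eqref{BFORM} with $m=0$ contribute to $\bcal_\gamma$ the even part of $A_0[Y]$, evaluated at $y$ if $\sigma=-1$ and at $iy$ if $\sigma=1$. This gives the main terms.

Now let $m\ge1$ and $e=\wt(\alpha)\le m$. The majorant of a series is obtained by replacing its coefficients by their moduli. Let $M$ be the majorant of $A_{m,\alpha}(Y,Y')$, and let $U$ be the sum of the majorants of the two components of $Y'-\xi_0$. We may assume $\|U\|_r\le1$. Each component of $c_l$ is majorized by $U^{(l)}/l!$. By the Leibniz rule, $A_{m,\alpha}(Y,Y')c^\alpha$ is majorized by $(MU^{|\alpha|})^{(e)}/e!$, so
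$$\big|[y^{2n}]A_{m,\alpha}(Y,Y')c^\alpha\big|\le\binom{2n+e}{e}[y^{2n+e}]\,MU^{|\alpha|}.$$
Moreover,
$$\binom{2n+e}{e}\le\frac{(2n+1)(2n+2)\cdots(2n+m)}{m!}\le\frac{(2n+2m-1)!!}{m!\,(2n-1)!!}.$$
So the contribution of $(m,\alpha)$ to $\bcal_\gamma$ has norm at most
$$\frac1{m!}\sum_nr^{2n+2m}\,[y^{2n+e}]\,MU^{|\alpha|}\le\frac{r^{2m-e}}{m!}\|MU^{|\alpha|}\|_r\le C^{m+1}r^m .$$
There are at most $C^m$ monomials of weight $\le m$, so the sum over $m\ge1$ is $O(r)$. Finally, $\bcal_\gamma$ is holomorphic because it is bounded and each of its Taylor coefficients is holomorphic.
\end{proof}

\subsection{Gluing the arcs; Proof of Proposition \ref{REAL}}

The arc \eqref{NEWARC} is the normal graph of
\begin{equation}\label{FGAMMA}
F_\gamma(\theta)=\eta_f\big(\theta,\sigma y(\theta)^2/2\big),\qquad\text{where}\quad y(\theta)+z_\gamma(y(\theta))=u_f(\theta).
\end{equation}
We use this formula on two sets. First, on the annulus $U_v$ we have $|u_f|\ge c$, so by \eqref{ZEST} the equation for $y$ has a unique solution $y=u_f+O(r^2)$. Therefore
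$$g_\gamma(f,Z)=F_\gamma-f_v\in H^\infty(U_v)$$
is holomorphic in $(f,Z)$, is $O(r^2)$ on our ball, and vanishes when $Z=0$. There is no loss of domain here, since \eqref{FGAMMA} involves $u_f$ only at the point $\theta$. Second, if $f$ and $Z$ are real and small, then $y\mapsto y+z_\gamma(y)$ is an analytic diffeomorphism of $\R$ by \eqref{ZEST}. So \eqref{FGAMMA} defines a real analytic function on the whole interval $D_v\cap\R$. The two definitions agree on $U_v\cap\R$.

Cauchy's formula with the kernel $\frac12\cot\frac{\theta'-\theta}2$ gives a decomposition $g_\gamma=g_\gamma^{\rm in}+g_\gamma^{\rm out}$. Here $g^{\rm in}_\gamma\in H^\infty(D_v)$, and $g_\gamma^{\rm out}$ is bounded and holomorphic on the cylinder minus the disc $|\theta-\theta_v|\le\delta/2$. Both parts are given by bounded linear maps which commute with complex conjugation. Choose real trigonometric polynomials $\zeta_\gamma$, equal to $1$ at the marked vertex of $\gamma$ and to $0$ at the other points of $V$. With new unknowns $t_\gamma\in\C$, put
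$$F^{\rm out}=\sum_\gamma\big(t_\gamma\zeta_\gamma+g_\gamma^{\rm out}\big).$$
We solve the following system for $(f,t,Z)$:
\begin{align}
f_a&=F^{\rm out}\quad(a\text{ unmarked}),\qquad f_v=F^{\rm out}-g_\gamma\quad(v\text{ the marked vertex of }\gamma),\label{EQ1}\\
L_\gamma(f)&=L\quad\text{for each orbit }\gamma,\label{EQ2}\\
\bcal_{\gamma_-}-\bcal_{\gamma_+}&=\sum_{j\ge0}\frac{\beta_j^\pi}{(2j-1)!!}\,y^{2j}\quad\text{for each pair }\pi.\label{EQ3}
\end{align}
Equation \eqref{EQ1} is an equation in $\hcal$, because $g_\gamma^{\rm out}-g_\gamma=-g_\gamma^{\rm in}$ extends to $D_v$. Equation \eqref{EQ3} is an equation in the even part of $W_r$. Its right side has a positive radius of convergence, by the hypothesis on $\beta_j^\pi$.

Write the system as $\Phi_r(f,t,Z)=0$. The map $\Phi_r$ is holomorphic and bounded on a ball, with radius and bound independent of $r$. By Lemma \ref{BOREL}, \eqref{COUSIN} and Cauchy's estimates, its differential at the origin differs by $O(r)$ from
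$$(f,t,Z)\longmapsto\Big(f-\sum_\gamma t_\gamma\zeta_\gamma,\quad\big(dL_\gamma(f)\big)_\gamma,\quad\big(Z_\pi'+d(a_{\gamma_-}-a_{\gamma_+})(f)\big)_\pi\Big).$$
The matrix $dL_\gamma(\zeta_{\gamma'})$ is diagonal, with entries $2\cos\phi\ne0$. The map $Z\mapsto Z'$ is an isometry of $\zcal_r$ onto the even part of $W_r$. So one can solve in turn for $t$, $f$ and $Z$, and $d\Phi_r(0)$ has an inverse bounded uniformly for small $r$.

At the origin, \eqref{EQ1} and \eqref{EQ2} hold. The error in \eqref{EQ3} is a convergent series which does not depend on $r$, and which is $O(y^{2J})$ by Lemma \ref{FINITE}. Hence $\|\Phi_r(0)\|=O(r^{2J})$. The second derivatives of $\Phi_r$ are uniformly bounded on a smaller ball. So for small $r$ the map $x\mapsto x-d\Phi_r(0)^{-1}\Phi_r(x)$ is a contraction of a ball of radius $O(r^{2J})$. Its fixed point solves the system, and it is real because $\Phi_r$ commutes with conjugation.

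Define $F$ on $\R/2\pi\Z$ to be $F_\gamma$ on each interval $D_v\cap\R$, and $F^{\rm out}$ at distance more than $\delta/2$ from the marked vertices. By \eqref{EQ1} these agree on the overlaps. So $F$ is real analytic on the whole circle, and $F=f_a$ near each unmarked vertex $a$. By \eqref{ZEST}, $z_\gamma=O(r)$ in $C^{2J}(\R)$, while $f$, $t$ and $g_\gamma$ tend to zero with $r$. Hence $F\to0$ in $C^{2J}$.

For small $r$, the analytic curve $X+F\nn$ therefore bounds a strictly convex domain in the given neighborhood. By \eqref{EQ2} and Lemma \ref{STABLE}, $L$ is a non-degenerate length, and its orbits are exactly the continuations of those of the configuration. Their marked arcs are the curves \eqref{NEWARC}. By \eqref{EQ3}, $b_j(\gamma_-)-b_j(\gamma_+)=\beta_j^\pi$ for every $j$ and $\pi$. With Proposition \ref{TRACE} and Corollary \ref{BJ}, this proves Proposition \ref{REAL}. \qed

\section{Flat configurations; Proofs of Theorems \ref{MAIN} and \ref{DIAM}}

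It remains to find smooth domains with flat configurations. In this section we draw the orbits first and the domain afterwards.

\begin{lemm}\label{INTERP}
Let $V\subset\R^2$ be a finite set with at least three points. Suppose that through each $a\in V$ we are given a germ of a curve with non-zero curvature, and that $V\setminus\{a\}$ lies strictly on the side of its tangent line towards which it bends. Then these germs lie on the boundary of a strictly convex domain, which may be taken arbitrarily close to the convex hull of $V$.
\end{lemm}

\begin{proof}
The set $V$ is the vertex set of a convex polygon, and each tangent direction lies strictly between the directions of the adjacent sides. We look for the radius of curvature $\varrho>0$ as a function of the tangent angle $\vartheta$. Between two consecutive tangent directions, $\varrho$ is prescribed near the endpoints and $\int\varrho\,e^{i\vartheta}d\vartheta$ must equal the corresponding side. Choose two bump functions supported just to the left and just to the right of the direction of that side. Then choose a positive function with the prescribed germs and very small integral. Adding suitable positive multiples of the two bumps to it gives $\varrho$.
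\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{MAIN}}]
That (1) implies (2) is Proposition \ref{SYMBOL}(3). For the converse, let $n$ be large. Inscribe in the unit circle four regular polygons, with $q=n,\ n+1,\ n+1,\ n+2$ vertices. Place them so that each has a vertex within $n^{-2}$ of the angle $0$ and no two have a common vertex. Their perimeters $2q\sin(\pi/q)$ differ by $O(n^{-3})$.

If $\theta\in[\pi/5,3\pi/5]$ is a vertex of a $q$-gon and $q'\neq q$, then $q'\theta\equiv(q'-q)\theta+O(1/n)$ is bounded away from $2\pi\Z$. So such a vertex is at distance at least $c/n$ from the vertices of the $q'$-gons. Multiply the vertices of the $n$-gon with angles in $[\pi/4,\pi/2]$ by $1+\tau$. For $\tau=O(n^{-3})$ this changes its perimeter by $(\pi/4+o(1))\tau$. So with $\tau=O(n^{-3})$ we can give it the perimeter of the $(n+1)$-gons. Do the same for the $(n+2)$-gon.

At each vertex take the external bisector as tangent line. These lines have turned by $O(n^{-2})$, and only at the moved vertices and their neighbors. For vertices $a\ne b$, the signed distance from $b$ to the tangent at $a$ was $|a-b|^2/2$. It has changed by $O(n^{-3}+n^{-2}|a-b|)$, and only if $|a-b|\ge c/n$. So it is still positive.

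Mark one vertex of each polygon. The curvature $\kappa$ at a vertex enters the Hessian of $\lcal$ in arclength only through a term $-2\kappa\cos\phi$ on the diagonal. So germs of large curvature at the unmarked vertices make the Hessian in their variables negative definite. At each marked vertex take the germ of the level curve of $S$. The Hessian of $S$ is the Hessian of the sum of the distances to the two neighbors, plus a non-negative term coming from the elimination of the unmarked variables. It is thus positive on the tangent line, and the level curve bends inward.

Lemma \ref{INTERP} now gives a strictly convex domain with four flat marked orbits of equal length. This length is less than the perimeter, since the orbits are inscribed convex polygons. After a dilation it equals $L$. The orbits form two pairs, with $\{n,n+1\}$ and $\{n+1,n+2\}$ reflections. One of the two phases is $\pm1$ and the other is $\pm i$. So any sequence as in (2) can be written as $\sum_\pi e_\pi\beta_j^\pi$ with real $\beta_j^\pi$ satisfying the same bound, and Proposition \ref{REAL} applies.
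\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{DIAM}}]
Let $\gamma_+$ be the equilateral triangle with vertices $M_0=(0,-1)$ and $M_\pm=(\pm\sqrt3/2,1/2)$ on the unit circle. Its length is $L=3\sqrt3$. Let $\gamma_-$ be the segment, traversed twice, between
$$Q_1=(0.1,\,-0.999),\qquad Q_2=(-0.1,\,-0.999+\sqrt{6.71}).$$
Since $|Q_1-Q_2|^2=27/4$, it also has length $L$. Let $\mathcal D$ be the closed disc with diameter $Q_1Q_2$. For each vertex $M$ of the triangle, one checks directly that:
\begin{itemize}
\item $Q_1\cdot M<1$, $Q_2\cdot M<1$, and $M$ is interior to $\mathcal D$;
\item of the angles which $MQ_1$ and $MQ_2$ make with the inward radius at $M$, one lies in $(0,\pi/4)$ and the other in $(\pi/4,\pi/2)$.
\end{itemize}
By the first property, Lemma \ref{INTERP} applies to the germs of the unit circle at the points $M$ and of $\p\mathcal D$ at $Q_1,Q_2$. In its proof we may keep $\varrho$ at most the radius of $\mathcal D$ on fixed neighborhoods of the tangent directions at $Q_1,Q_2$. If the domain is close enough to the convex hull of the five points, it then lies in $\mathcal D$. Both orbits are regular polygons in circles, so with any marked vertices they are flat marked orbits. For $B=\Dir$ they form a pair. Apply Proposition \ref{REAL} with $\beta_j^\pi=0$ to get an analytic domain $\Omega$ in which $L$ is silent.

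We check that we can arrange $L=2\diam\Omega$. By the second property, a link from $Q_1$ or $Q_2$ to a point $M$ is not reflected to any of the five vertices. So the only periodic orbits on these vertices are $\gamma_\pm$ and their iterates, and Step 1 of Lemma \ref{FINITE} can be omitted. Step 2 moves the marked arc of $\gamma_-$ inward, and moves that of $\gamma_+$ within the interior of $\mathcal D$. Step 3 moves the boundary inward. The domain $\Omega_1$ obtained after Step 3 thus lies in $\mathcal D$ and has diameter $L/2$. We may take $\Omega$ arbitrarily $C^3$-close to $\Omega_1$. A diameter of $\Omega$ is a two-link orbit of length close to $L$. By Lemma \ref{STABLE} it is the continuation of $\gamma_-$, whose length is $L$.

For $B=\Neu$, the factors $\iota^qi^{n_+}$ of the two orbits are $(-i)^2=-1$ and $(-i)^3i=-1$. Since both $b_0$ are positive, $\beta_0\ne0$, and $w_\Omega^\Neu$ is singular at $L$.
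\end{proof}

\section{Flat pairs near a given domain; Proof of Theorem \ref{DENSE}}

Theorem \ref{DENSE} follows from Proposition \ref{REAL}, with $\beta_j^\pi=0$, and the next proposition.

\begin{prop}\label{FLATDENSE}
For every $N\ge2$, every strictly convex domain is a $C^N$ limit of strictly convex domains with a flat configuration consisting of one pair.
\end{prop}

\subsection{Approximate orbits near the boundary}

We recall a construction of Lazutkin \cite{La73}, with a proof, in the form we need. Let $P=|\p\Omega|$ and $\mu=\frac1{24}\big(\int\kappa^{2/3}ds\big)^3$. Parametrize the boundary by $\theta\in\R/\Z$, with $d\theta$ proportional to $\kappa^{2/3}ds$. The signed length $R(\theta,\theta')$ of a short chord is smooth and antisymmetric. A short arc of length $l$ exceeds its chord by $\kappa^2l^3/24+O(l^4)$. It follows that
\begin{equation}\label{CHORD}
R(\theta,\theta')=s(\theta')-s(\theta)-\mu(\theta'-\theta)^3+(\theta'-\theta)^5\tilde R(\theta,\theta'),
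\end{equation}
with $\tilde R$ smooth. For a small $\omega>0$ and a lift $\Psi$ of a circle diffeomorphism, put
$$E(x)=\p_2R\big(\Psi(x-\omega),\Psi(x)\big)+\p_1R\big(\Psi(x),\Psi(x+\omega)\big).$$

\begin{lemm}\label{LAZ}
For each $M$ there is a polynomial $\Psi=x+\sum_{n\ge1}\omega^n\psi_n(x)$ in $\omega$, with smooth periodic coefficients, such that $E=O(\omega^M)$ in $C^\infty$. It can be chosen to depend smoothly on the parameter in a smooth family of domains.
\end{lemm}

\begin{proof}
By \eqref{CHORD}, $E=O(\omega^4)$ for $\Psi=x$. Adding $\omega^n\psi_n$ to $\Psi$ changes $E$ by $6\mu\,\omega^{n+3}\psi_n''+O(\omega^{n+4})$. Also
$$\int_0^1E\,\Psi'\,dx=\int_0^1\frac d{dx}R\big(\Psi(x),\Psi(x+\omega)\big)\,dx=0 .$$
So the leading coefficient of $E$ has mean zero, and it can be removed by a choice of $\psi_n$ with mean zero.
\end{proof}

Let $\omega=p/q$ in lowest terms, and let $\ell(x)$ be the length of the closed polygon with vertices $\theta_j=\Psi(x+j\omega)$, $0\le j<q$. Then
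\begin{equation}\label{ELL}
\ell(x)=pP-\mu\frac{p^3}{q^2}\big(1+O(\omega)\big),\qquad\ell'=O(q\omega^M)\ \text{ in }C^\infty .
\end{equation}
At this polygon $\p_j\lcal=E(x+j\omega)$. Let $H$ be the Hessian of $\lcal$ there, and put $v_j=\Psi'(x+j\omega)$. Differentiating in $x$ gives $(Hv)_j=O(\omega^M)$. The matrix $H$ is cyclic tridiagonal, with $H_{j,j+1}\ge c\omega$ by \eqref{CHORD}, and
$$\sum_{j,l}H_{jl}\,v_j\xi_j\,v_l\xi_l=\sum_jv_j(Hv)_j\xi_j^2-\sum_jH_{j,j+1}v_jv_{j+1}(\xi_{j+1}-\xi_j)^2 .$$
If $\xi_0=0$, then $\sum(\xi_{j+1}-\xi_j)^2\ge q^{-2}\sum\xi_j^2$. So the Hessian $H'$ in $\theta_1,\dots,\theta_{q-1}$ satisfies
\begin{equation}\label{HESS}
H'\le-c\,\omega q^{-2}+O(\omega^M).
\end{equation}

\subsection{Proof of Proposition \ref{FLATDENSE}}

Replace the radius of curvature $\varrho(\vartheta)$ by $\varrho+t\cos2\vartheta$. This preserves $P$. The integral $\int\kappa^{2/3}ds=\int(\varrho+t\cos2\vartheta)^{1/3}d\vartheta$ is strictly concave in $t$. So there are arbitrarily small $t',t''$ and a number $\mu_*$ with $\mu(t')<\mu_*<\mu(t'')$.

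Fix a large $M$. Let $q_1$ be a large power of $2$, and let $p$ be an odd integer within distance $1$ of $(Pq_1^2/\mu_*)^{1/3}$. Put
$$p_1=p,\qquad p_2=p-1,\qquad q_2=4p_2^2-1 .$$
The fractions $\omega_i=p_i/q_i$ are in lowest terms, $c/p\le\omega_i\le Cp^{-1/2}$, and $q_1\equiv q_2+1\pmod 4$. By \eqref{ELL}, the lengths of the two families of polygons satisfy
$$\ell_1(0)-\ell_2(0)=P\big(1-\mu(t)/\mu_*\big)+o(1),\qquad p\to\infty .$$
So for large $p$ there is a $t$ between $t'$ and $t''$ with $\ell_1(0)=\ell_2(0)$. We work in this domain and call the common value $L$. All estimates are uniform in $t$. By \eqref{ELL}, $p_2P-L$ is positive and comparable to $1/p$.

Call a quantity \emph{moderate} if it is $O(p^C)$, and \emph{negligible} if it is $O(p^{C-M/2})$, where the exponent $C$ depends on $N$ but not on $M$. For either family, let $\Lambda(x,\eta,d)$ be the length of the polygon obtained by displacing the vertex $\theta_0$ by $\eta\nn$ and replacing $\theta_j$ by $\theta_j+d_j$ for $1\le j<q$. On $|\eta|+|d|\le p^{-2}$ the links have length at least $c/p$, so the derivatives of $\Lambda$ of order at most $N+3$ are moderate. By \eqref{HESS}, $\nabla_d^2\Lambda(x,0,0)$ is negative definite with moderate inverse. The gradient $\nabla_d\Lambda(x,0,0)$ is negligible in $C^N$.

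For large $M$ the implicit function theorem gives a critical point $d(x,\eta)$ for $|\eta|\le p^{-C}$, with moderate derivatives and negative definite Hessian. At $\eta=0$,
$$d=-\Big(\int_0^1\nabla_d^2\Lambda(x,0,\tau d)\,d\tau\Big)^{-1}\nabla_d\Lambda(x,0,0),$$
which is negligible in $C^N$. Let $S(x,\eta)$ be the critical value. By \eqref{ELL}, $S(x,0)-L$ is negligible in $C^N$. Also $\p_\eta S\ge c\omega$. By the same argument, the level set $\{S=L\}$ is a graph $\eta=\eta(x)$ which is negligible in $C^N$.

Take $x_1=0$ for the first family and $x_2=1/(2q_1q_2)$ for the second. For large $p$, the $q_1+q_2$ vertices of these two polygons are at least $p^{-4}$ apart. Let $\eta_1,\eta_2$ be the two graphs just found. Multiply $\eta_i$ by a cutoff at scale $p^{-5}$ which equals $1$ near $x_i$, and displace the boundary by the results. This change is negligible in $C^N$. It does not touch the arcs near the other vertices, which are negligibly close to those of the approximate polygons.

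Near $x_i$ the new boundary is a level curve of $S$. Since $\nabla S$ is the sum of the unit vectors along the two links ending at the displaced vertex, the law of reflection holds there as well. We obtain two flat marked orbits of length $L$ without common vertices, and they form a pair. The perimeter has changed negligibly, so $L$ is not one of its multiples. Choosing $t',t''$ small, then $M$ large, then $p$ large, proves the proposition. \qed

\section{Appendix on analytic symbols; Proof of Proposition \ref{SYMBOL}}

The estimates below are of the kind familiar from the theory of analytic symbols \cite{Sj82}. We include them because we need to track the dependence on the boundary. Let $u=e^{ik\psi}\sum u_m(ik)^{-m}$ be a formal wave incident on a curve $Y$ at $x=Y(0)$, and let $\xi=Y'(0)$. Write $\rcal u=e^{ik\psi}\sum r_m(ik)^{-m}$, omitting a factor $ik$ if $B=\Dir$.

\begin{lemm}\label{REFL}
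\begin{enumerate}
\item The value $r_m(x)$ is a linear combination of the derivatives $\p^\lambda u_n(x)$, $n\le m$. The coefficient of $\p^\lambda u_n(x)$ is a polynomial of weight at most $m-n$ in the $c_l$, depending analytically on $\xi$ and on a finite jet of $\psi$ at $x$.
\item Suppose that $Y$, $\psi$, $u_m$ are holomorphic on fixed complex neighborhoods, that $Y$ and $\psi$ are uniformly bounded, that $(\xi,\nabla\psi(x))$ is close to a fixed real transversal pair, and that $|u_m|\le C^{m+1}m!$. Then $|r_m|\le C_1^{m+1}m!$ on a smaller fixed neighborhood, uniformly in these data, and $r_m$ depends holomorphically on them.
\end{enumerate}
\end{lemm}

\begin{proof}
(1) The homogeneous Taylor polynomials of $\psi^{\mathrm r}$ and of the $u_m^{\mathrm r}$ at $x$ are found recursively. The eikonal or transport equation gives their derivative in the direction of the reflected ray, and the boundary condition gives their value at $\xi$. So $r_m(x)$ is linear in the $\p^\lambda u_n(x)$ and polynomial in the $c_l$ and the $\p^\lambda\psi(x)$, $|\lambda|\ge2$, with coefficients analytic in $\xi$ and $\nabla\psi(x)$. The recursion is invariant under the rescaling
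$$Y\to\tau^{-1}Y(\tau\,\cdot),\qquad\psi\to\tau^{-1}\psi(\tau\,\cdot),\qquad u_n\to\tau^nu_n(\tau\,\cdot),\qquad k\to\tau k .$$
This multiplies $c_l$, $\p^\lambda\psi$, $\p^\lambda u_n$ and $r_m$ by $\tau^l$, $\tau^{|\lambda|-1}$, $\tau^{n+|\lambda|}$ and $\tau^m$ respectively. The bound on the weight follows.

(2) Use coordinates $(y,t)$, where $t$ is the distance along the reflected ray from $Y(y)$. By transversality they are holomorphic coordinates on a region $d:=\ep_0-|y|-|t|>0$, with $\ep_0\le1$ uniform. Let $U_m$ be $u_m^{\mathrm r}$ divided by the solution of the homogeneous transport equation which equals $1$ at $t=0$. The transport equations and the boundary condition become
$$\p_tU_m=T_2U_{m-1},\qquad U_m|_{t=0}=h_m+(T_1U_{m-1})|_{t=0}.$$
Here $T_j$ is a differential operator of order at most $j$ with bounded holomorphic coefficients, $T_1=0$ if $B=\Dir$, and $|h_m|\le C^{m+1}m!$. Suppose $|U_{m-1}|\le M(m-1)!\,d^{1-m}$. Cauchy's estimates on discs of radius $d/(2m+2)$ give
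$$|T_1U_{m-1}|\le CMm!\,d^{-m},\qquad|T_2U_{m-1}|\le CM(m+1)!\,d^{-m-1}.$$
The integral of $d^{-m-1}$ along the segment from $0$ to $t$ is at most $d^{-m}/m$. Hence $|U_m|\le(C^{m+1}+3CM)\,m!\,d^{-m}$, and the claim follows by induction.
\end{proof}

\begin{proof}[\textbf{Proof of Proposition \ref{SYMBOL}}]
By \eqref{CHAIN}, the amplitude $\sum a_m(ik)^{-m}$ is built from $q$ copies of \eqref{GREEN} by a fixed number of operations. Up to powers of $ik$, these are $\rcal$, $(ik)^{-1}\p_\nu$, $(ik)^{-1}\p_s$, restriction to the boundary, multiplication by $X\cdot\nn$, sums and products. Each preserves the property that the $m$th coefficient is a polynomial of weight at most $m$ in the variables $c_l$ of the marked arc. For $\rcal$ this is Lemma \ref{REFL}(1), and $\p_s$ raises the weight by at most one. The phase depends on the marked arc only through the point $x$, so stationary phase in the unmarked variables preserves the property as well. The leading amplitude depends on $\xi$ only through its direction, and $ds=|\xi|\,dy$. This proves (1).

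Now let the data be analytic. The coefficients in \eqref{GREEN} are at most $m!$. Each of the operations above preserves bounds of the form $C^{m+1}m!$ on complex neighborhoods, after shrinking them; for $\rcal$ this is Lemma \ref{REFL}(2). So does stationary phase. Indeed, choose holomorphic Morse coordinates, depending holomorphically on the parameters, in which the phase is a constant plus $\frac12\sum\pm s_j^2$, and let $\mathcal J$ be the Jacobian. The $m$th coefficient of the expansion is
$$\sum_{n\le m}\frac1{n!}\Big(-\frac12\sum_j\pm\p_j^2\Big)^n(\mathcal Ja_{m-n})(0),$$
which is bounded by $C^{m+1}\sum_n(2n)!\,(m-n)!/n!\le C_1^{m+1}m!$. Applying this in all $q$ variables proves (3).

To prove (2), apply it in the unmarked variables, taking as marked arc the complex curve
$$Y(y)=x+\xi y+\sum_{l=1}^m\frac{c_l}{l+1}\,y^{l+1},$$
where the components of the $c_l$ range over the unit disc. These curves are bounded on $|y|<1/2$, uniformly in $m$ and the $c_l$. We obtain $|A_m[Y](0)|\le C^{m+1}m!$ on this polydisc, for $(f,x,\xi)$ in a fixed complex neighborhood, with holomorphic dependence on $(f,x,\xi)$. The $A_{m,\alpha}$ are the coefficients of the polynomial $A_m[Y](0)$ in the $c_l$, so Cauchy's inequalities give $|A_{m,\alpha}|\le C^{m+1}m!$.
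\end{proof}

\end{document}
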